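\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\mathrm e}
\newcommand{\iu}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diver}{div}

\begin{document}

\title{Validity of Whitham's modulation equations\\ for non-integrable wave trains over long times}
\author{Claude}
\date{Autonomous unpublished manuscript}
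\maketitle

\begin{abstract}
Whitham's modulation equations are justified over their natural time scale for periodic travelling waves of finite amplitude, without integrability or gauge symmetry. The equations treated are the nonlinear Klein--Gordon equation in any dimension and the generalized Korteweg--de Vries equation, both with an arbitrary analytic nonlinearity. Given an analytic solution of Whitham's equations for non-degenerate waves, varying on the length scale $\eps^{-1}$, there are exact solutions that follow it with an $O(\eps)$ error over times of order $\eps^{-1}$. The waves need not be stable, and the modulation equations need not be hyperbolic. For spectrally stable waves of the generalized Korteweg--de Vries equation with strictly hyperbolic modulation equations, the approximation holds on every compact time interval on which the modulation is analytic. The proofs rest on a modulated Fourier expansion with an exponentially small defect, which is constructed for a general class of analytic equations with conservation laws.
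\end{abstract}

\section{Introduction}

Whitham's modulation theory \cite{W65,W74} is the standard description of slowly varying nonlinear waves in dispersive media. Its classical examples are the nonlinear Klein--Gordon equation and the (generalized) Korteweg--de Vries equation,
\begin{align}
u_{\tau\tau}-\Delta_\xi u+V'(u)&=0, && \xi\in\R^d, \label{kg}\\
u_\tau+(V'(u))_\xi+u_{\xi\xi\xi}&=0, && \xi\in\R. \label{kdv}
\end{align}
They have families of periodic travelling waves, or wave trains. Let the parameters of such a wave vary over distances $\eps^{-1}$, with $0<\eps\ll1$. Three time scales then appear:
\begin{itemize}
\item the wave oscillates on the time scale $\eps^0$,
\item if it is unstable, perturbations of size $\eps^N$ can become large on the time scale $\log(1/\eps)$,
\item amplitude and wave number change on the time scale $\eps^{-1}$.
\end{itemize}
Whitham's equations are a first-order system for the last of these motions, obtained by formal averaging. The validity problem asks whether a solution of that system is followed by true solutions of the wave equation for
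\begin{equation}\label{scale}
0\le\tau\le T/\eps,\qquad\text{with $T>0$ independent of $\eps$.}
\end{equation}
Formal expansions go back to Luke \cite{L66}. An expansion of fixed order combined with Gronwall's lemma reaches only the logarithmic time scale.

For dispersive equations, answers on the time scale \eqref{scale} are known in two situations. Integrable equations can be treated by inverse scattering \cite{LL83,DVZ97,BM13}. Equations with a gauge symmetry have plane waves that become constant states in polar coordinates. This is used for nonlinear Schr\"odinger equations in \cite{G93,DS09,BKS20} with analytic data and in \cite{BKZ21} with Sobolev data. For general wave trains, Whitham's equations are known to describe the spectrum of the linearization near the origin \cite{JZ10,BNR14}, and for the Korteweg--de Vries equation also the linearized dynamics \cite{R18}. Nonlinear results exist for stable waves of parabolic systems \cite{DSSS09}, where diffusion damps the error. To our knowledge, nonlinear validity on the time scale \eqref{scale} has remained open for finite-amplitude waves of \eqref{kg} and \eqref{kdv} outside the integrable cases. We prove it here for analytic modulations.

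Our approach is adapted from the analysis of charged particles in a strong magnetic field by Hairer, Lubich and Shi \cite{HLS22}; see \cite{GHL18} for a survey of the underlying technique. There the solution is written as a modulated Fourier expansion. A few modulation functions obey differential equations and determine all the others. Conservation laws result from multiplying the modulation system by suitable modulation functions and summing, and long times are reached by patching short intervals. None of this needs a transformation to normal form, which makes the approach suitable for waves whose linearization is not explicitly known.

In Section 2 we describe the class of equations, their wave trains and Whitham's equations. In Section 3 we make the non-degeneracy assumptions explicit for \eqref{kg} and \eqref{kdv}.

In Section 4 we construct a modulated Fourier expansion with a defect $O(\e^{-c/\eps})$. Such a bound was obtained in \cite{CHL03} for ordinary differential equations with a constant high frequency. Here all harmonics are of size $O(1)$, the phase is an unknown, and the modulation equations lose derivatives. We solve the whole modulation system by one contraction argument in a space of formal power series. The norms are those of Nagumo \cite{N42}, combined with factorial weights as for analytic symbols \cite{S82} and in singular perturbation theory \cite{CRSS00}. Strongly nonlinear expansions of this type were also used by Lebeau \cite{Le01} to prove instability for supercritical wave equations.

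In Section 5 we deduce validity on the time scale \eqref{scale} without any stability assumption. The observation that an exponentially small defect outweighs the Gronwall factor is due to G\'erard \cite{G93} in the Schr\"odinger case; see also \cite{T08}.

In Section 6 we remove the restriction on $T$ for spectrally stable waves of \eqref{kdv}, by comparing the modulated wave locally with exact wave trains.

In summary, Whitham's equations describe true solutions of \eqref{kg} and \eqref{kdv} on the time scale for which they were derived. The results concern single-phase waves, analytic modulations, and initial data that contain the higher-order terms of the expansion. We make no claim for modulations of finite smoothness, for unprepared data, or for times after the modulation has broken.

\section{Wave trains and their modulation equations}

\subsection{Equations with conservation laws}

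A differential function of order $r$ is an expression $G[u]=G\bigl((\partial^\alpha u)_{|\alpha|\le r}\bigr)$, where $\partial^\alpha$ denotes derivatives in $(\tau,\xi)\in\R^{1+d}$ and $G$ is real-analytic on an open set. We consider an equation, or a square system,
\begin{equation}\label{pde}
\cE[u]=0
\end{equation}
of order $r$ with $p$ conservation laws. By this we mean that, identically in $u$,
\begin{equation}\label{cons}
\mu_i[u]\cdot\cE[u]=\partial_\tau\rho_i[u]+\diver_\xi\sigma_i[u],\qquad i=1,\dots,p,
\end{equation}
where $\mu_i$ has order at most $r$, and $\rho_i$ and $\sigma_i=(\sigma_{i1},\dots,\sigma_{id})$ have order at most $r-1$.

The slow variables are $(t,x)=(\eps\tau,\eps\xi)$, and we write $\partial_0=\partial_t$ and $\partial_j=\partial_{x_j}$. Let $U(t,x,\theta)$ be a function of these and of $\theta\in\T=\R/2\pi\mathbb Z$, and let $\kappa(t,x)=(\kappa_0,\dots,\kappa_d)=(\omega,k)$. We put
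\[
D_j=\kappa_j\partial_\theta+\eps\partial_j,\qquad D^\alpha=D_0^{\alpha_0}\cdots D_d^{\alpha_d},\qquad
G^\eps(U,\kappa)=G\bigl((D^\alpha U)_{|\alpha|\le r}\bigr).
\]
If $\kappa=\nabla_{t,x}\phi$ and $u=U(t,x,\phi/\eps)$, then $G[u]$ is the value of $G^\eps(U,\kappa)$ at $\theta=\phi/\eps$. The expression $G^0(U,\kappa)$ contains only $\theta$-derivatives.

Let $\av{\cdot}$ be the mean over $\theta$. When $\kappa$ is a gradient, the $D_j$ are commuting derivations, so \eqref{cons} holds with $D_j$ in place of the derivatives. Since $\av{D_jg}=\eps\partial_j\av g$, we obtain
\begin{equation}\label{avcons}
\av{\mu_i^\eps\cdot\cE^\eps}=\eps\bigl(\partial_t\av{\rho_i^\eps}+\diver_x\av{\sigma_i^\eps}\bigr).
\end{equation}
Written in Fourier coefficients, this is the summation that produces the almost-invariants in \cite[Section 7]{HLS22}. In particular,
\begin{equation}\label{orth}
\av{\mu_i^0(U,\kappa)\cdot\cE^0(U,\kappa)}=0\qquad\text{for all $U=U(\theta)$ and all constant $\kappa$.}
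\end{equation}

\subsection{Non-degenerate wave trains}

A wave train is a solution $u=U(\omega\tau+k\cdot\xi)$ with a non-constant $2\pi$-periodic profile $U$. Thus $\cE^0(U,\kappa)=0$. We call it \emph{non-degenerate} if the following conditions hold.
\begin{itemize}
\item[(A1)] The linearization of $\cE^0$ with respect to $U$ is an ordinary differential operator of order $r$ with invertible leading coefficient.
\item[(A2)] The $p$ functions $\mu_i^0(U,\kappa)$ of $\theta$ are linearly independent.
\item[(A3)] If the derivatives of $\cE^0$ and of all $\av{\rho_i^0}$ with respect to $(U,\omega)$ vanish in a direction $(\hat U,\hat\omega)$ with $2\pi$-periodic $\hat U$, then $(\hat U,\hat\omega)$ is a multiple of $(U',0)$.
\end{itemize}
We use the mean densities $I=(\av{\rho_i^0})_{i=1}^p$ and the wave vector as parameters, $a=(I,k)\in\R^{p+d}$. Given a wave train $(\bar U,\bar\kappa)$ with parameter $\bar a$, we set $\bar\mu_i=\mu_i^0(\bar U,\bar\kappa)$. For $W=(U,\omega,\lambda)$ with $\lambda\in\R^p$ we define
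\begin{equation}\label{Phi}
\Phi^\eps(W,a)=\Bigl(\cE^\eps(U,\kappa)-\sum_{i}\lambda_i\bar\mu_i,\ \ \av{\rho^\eps(U,\kappa)}-I,\ \ \av{\partial_\theta\bar U\cdot(U-\bar U)}\Bigr).
\end{equation}
Then $\Phi^0(\bar W,\bar a)=0$ for $\bar W=(\bar U,\bar\omega,0)$.

\begin{lemma}\label{lem:border}
For a non-degenerate wave train and every integer $s\ge1$, the derivative $\Phi_W=\partial_W\Phi^0(\bar W,\bar a)$ is an isomorphism from $H^{s+r}(\T)\times\R\times\R^p$ onto $H^s(\T)\times\R^p\times\R$.
\end{lemma}

\begin{proof}
By (A1) the operator is Fredholm of index zero. Let $(\hat U,\hat\omega,\hat\lambda)$ be in its kernel. Differentiating \eqref{orth} at the wave train shows that the range of the linearization of $\cE^0$ is orthogonal to every $\bar\mu_i$. Hence $\hat\lambda=0$ by (A2). By (A3), $(\hat U,\hat\omega)$ is a multiple of $(\bar U',0)$, and the last component of \eqref{Phi} forces this multiple to vanish.
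\end{proof}

The implicit function theorem now solves $\Phi^0(W,a)=0$ for $a$ near $\bar a$, and \eqref{orth} with (A2) gives $\lambda=0$. So non-degenerate wave trains come in analytic families parametrized by $a$. We fix such a family $\bigl(U(\cdot\,;a),\omega(a)\bigr)$, real-analytic on an open set $\mathcal A\subset\R^{p+d}$ with values in $H^s(\T)\times\R$ for every $s$.

\subsection{Whitham's equations}

The modulation equations of \cite{W65} are the averaged conservation laws together with the compatibility condition for the phase:
\begin{equation}\label{whitham}
\partial_tI_i+\diver_x\av{\sigma_i^0}=0,\qquad \partial_tk-\nabla_x\omega=0.
\end{equation}
Here the averages and $\omega$ are evaluated on the wave train with parameter $a=(I,k)$. We abbreviate the system as $\partial_ta+\sum_{j=1}^d\partial_jF_j(a)=0$. It is called strictly hyperbolic on a set $\cK\subset\mathcal A$ if $d=1$ and $F_1'(a)$ has real simple eigenvalues for all $a\in\cK$.

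Fix $m>d/2$ and let $w(x)=(1+|\Re x|)^{-m}$. An \emph{analytic modulation} on $[0,T]$ is a solution $\bar a=(\bar I,\bar k)$ of \eqref{whitham} on $[0,T]\times\R^d$ with the following properties:
\begin{itemize}
\item its values lie in a compact set $\cK\subset\mathcal A$, and $\bar k(0,\cdot)$ is a gradient;
\item it extends holomorphically to all complex points within a fixed distance of $[0,T]\times\R^d$, and $|\nabla_{t,x}\bar a|\le Cw(x)$ there.
\end{itemize}
There is then a phase $\phi$ with $\nabla_{t,x}\phi=(\omega(\bar a),\bar k)$. Analytic initial data generate such modulations, whatever the type of the system \eqref{whitham}; see Remark~\ref{rem:ck}.

\section{Two model equations}

In both examples $V$ is real-analytic on an open interval containing the values of the waves.

\subsection{Nonlinear Klein--Gordon equation}

For \eqref{kg} we take $r=2$, $p=1$ and the conservation of energy:
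\[
\mu=u_\tau,\qquad \rho=\tfrac12u_\tau^2+\tfrac12|\nabla_\xi u|^2+V(u),\qquad \sigma=-u_\tau\nabla_\xi u .
\]
For either sign, let $Y(\cdot\,;E)$ be a family of non-constant periodic solutions of $Y''\pm V'(Y)=0$, with energy $E=\frac12Y'^2\pm V(Y)$ and period $2\pi/\nu(E)$. The wave trains are
\[
U(\theta)=Y(\theta/\nu(E);E),\qquad \omega^2=|k|^2\pm\nu(E)^2 .
\]
With $M(E)=\av{U'^2}$, their mean energy is $I=|k|^2M(E)\pm E$.

\begin{lemma}\label{lem:kg}
Such a wave train is non-degenerate if $\omega\ne0$ and $|k|^2M'(E)\pm1\ne0$.
\end{lemma}

For each periodic orbit $Y$, this excludes at most two values of $|k|$.

\begin{proof}
Condition (A1) holds since $\omega^2\ne|k|^2$, and (A2) since $\omega U'\ne0$. For fixed $k$, the nearby solutions of the profile equation, of any period, are
\[
Y\bigl((\theta+\vartheta)\,\bigl|\omega^2-|k|^2\bigr|^{-1/2};E\bigr).
\]
Their derivatives with respect to $(\vartheta,E,\omega)$ span the three-dimensional space of solutions $(\hat U,\hat\omega)$ of the linearized equation. Such a derivative is $2\pi$-periodic only if the period is stationary in its direction, that is, if $\omega\hat\omega=\pm\nu\nu'\hat E$. The variation of $I$ is then $(|k|^2M'\pm1)\hat E$. If it vanishes, then $\hat E=\hat\omega=0$, which is (A3).
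\end{proof}

\subsection{Generalized Korteweg--de Vries equation}

For \eqref{kdv} we take $r=3$, $p=2$ and
\begin{align*}
\mu_1&=1, & \rho_1&=u, & \sigma_1&=V'(u)+u_{\xi\xi},\\
\mu_2&=u, & \rho_2&=\tfrac12u^2, & \sigma_2&=uV'(u)-V(u)+uu_{\xi\xi}-\tfrac12u_\xi^2 .
\end{align*}
The wave trains are $u=Y(\xi-\nu\tau)$, where $Y$ is a periodic solution of $Y''+V'(Y)-\nu Y=B$ with energy $E$ and period $2\pi/k$. Here $k>0$ and $\omega=-\nu k$.

\begin{lemma}\label{lem:kdv}
Such a wave train is non-degenerate if $\det\,\partial(k,I_1,I_2)/\partial(\nu,B,E)\ne0$.
\end{lemma}

This is the usual condition under which \eqref{whitham} is an evolution system for the three wave parameters; cf.\ \cite{JZ10,BNR14}.

\begin{proof}
Conditions (A1) and (A2) hold since $k\ne0$ and $U$ is not constant. The solutions $(\hat U,\hat\omega)$ of the linearized profile equation form a four-dimensional space. It is spanned by the derivatives of $Y((\theta+\vartheta)/k;\nu,B,E)$ with respect to $(\vartheta,\nu,B,E)$, with the factor $1/k$ held fixed. If $\hat U$ is $2\pi$-periodic, then the period of $Y$ is stationary in this direction. If $I_1$ and $I_2$ are stationary too, then $\hat\nu=\hat B=\hat E=0$.
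\end{proof}

\section{Modulated Fourier expansions}

We return to the general equation \eqref{pde} and look for an approximate solution
\begin{equation}\label{mfe}
\tilde u(\tau,\xi)=\tilde U\bigl(t,x,\tilde\phi(t,x)/\eps\bigr)=\sum_{j\in\mathbb Z}z^j(t,x)\,\e^{\iu j\tilde\phi(t,x)/\eps}.
\end{equation}
Its leading term will be Whitham's approximation
\begin{equation}\label{uW}
u_{\rm W}(\tau,\xi)=U\Bigl(\frac{\phi(t,x)}{\eps}+\phi_1(t,x);\ \bar a(t,x)\Bigr).
\end{equation}
The shift $\phi_1$ is independent of $\eps$. It arises because an $O(\eps)$ correction of the frequency accumulates over times $\eps^{-1}$.

\begin{theorem}\label{thm:mfe}
Let $\bar a$ be an analytic modulation on $[0,T]$ of a family of non-degenerate wave trains of \eqref{pde}, and let $\ell\ge0$ be an integer. There are $T_0\in(0,T]$, $c>0$ and a bounded real-analytic function $\phi_1$ with $\phi_1(0,\cdot)=0$ such that, for all sufficiently small $\eps$, there is a real function \eqref{mfe} on $[0,T_0/\eps]\times\R^d$ with the following properties.
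\begin{itemize}
\item[(a)] It is close to Whitham's approximation:
\[
|\partial^\alpha(\tilde u-u_{\rm W})(\tau,\xi)|\le C\eps\,w(\eps\xi),\qquad|\alpha|\le\ell .
\]
\item[(b)] Its defect is exponentially small:
\[
|\partial^\alpha\cE[\tilde u](\tau,\xi)|\le C\e^{-c/\eps}\,w(\eps\xi),\qquad|\alpha|\le\ell .
\]
\item[(c)] If \eqref{whitham} is strictly hyperbolic on $\cK$, one can take $T_0=T$.
\end{itemize}
The numbers $T_0$, $c$, $C$ depend on the equation, the family of waves, $\bar a$ and $\ell$, but not on $\eps$.
\end{theorem}

The proof occupies the next three subsections.

\subsection{The linearized Whitham equations}

Let $\delta\le1$ be a real Lipschitz function on $\C^{1+d}$, and let $\Omega=\{\delta>0\}$. For a holomorphic function $v$ on $\Omega$ with values in a Banach space we put
\[
|v|_n=\sup_\Omega\ \delta(t,x)^n\,\frac{\|v(t,x)\|}{w(x)},\qquad n\ge1 .
\]
Let $K_j\ge1$ be a Lipschitz constant of $\delta$ in the $j$th variable. On the disc of radius $\delta/(K_j(n+1))$ in this variable, $\delta$ decreases at most by the factor $n/(n+1)$, and $w$ changes by a bounded factor. Cauchy's estimate and $(1+1/n)^n\le\e$ therefore give Nagumo's inequality
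\begin{equation}\label{nagumo}
|\partial_jv|_{n+1}\le CK_j\,(n+1)\,|v|_n ,
\end{equation}
with $C$ depending only on $m$. The next lemma recovers this loss. It concerns the problem
\begin{equation}\label{lin}
\partial_tb+\sum_{j=1}^d\partial_j(A_jb)=g,\qquad b(0,\cdot)=0,\qquad A_j=F_j'(\bar a).
\end{equation}

\begin{lemma}\label{lem:lin}
One can choose $\delta$, $T_0\in(0,T]$ and $\delta_0>0$ such that $\Omega$ lies within any prescribed positive distance of $[0,T]\times\R^d$, $\delta\ge3\delta_0$ on $[0,T_0]\times\R^d$, and the following holds. For holomorphic $g$ with $|g|_{n+1}<\infty$, problem \eqref{lin} has a unique holomorphic solution $b=\cS g$ on $\Omega$, and
\begin{equation}\label{gain}
|\cS g|_n\le\frac Cn\,|g|_{n+1},\qquad n\ge1,
\end{equation}
with $C$ independent of $n$. In the strictly hyperbolic case one can take $T_0=T$.
\end{lemma}

\begin{proof}
The domains below are connected, so uniqueness follows from the Taylor expansion at $t=0$. Let $r_0\in(0,1)$ be small.

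(a) In the general case take $\delta=r_0-|\Im x|-K|t|$ with $K\ge1$. Let $Jg=\int_0^tg\,\dd t'$, integrated along the straight segment. Since
\[
\int_0^\infty(\delta+Ky)^{-n-1}\,\dd y=\frac{\delta^{-n}}{Kn},
\]
we have $|Jg|_n\le|g|_{n+1}/(Kn)$. In \eqref{nagumo} we can take $K_j=1$ for $j\ge1$. The operator $b\mapsto J\sum_j\partial_j(A_jb)$ thus has norm at most $C/K$ with respect to $|\cdot|_n$, where $C$ is independent of $n$ and $K$. For $K\ge2C$, a Neumann series solves \eqref{lin} and gives \eqref{gain}. We put $T_0=\min(T,r_0/(2K))$.

(b) In the strictly hyperbolic case, the eigenvalues $\Lambda_i(t,x)$ of $A_1$ are simple and holomorphic in a thin convex neighbourhood of $[0,T]\times\R$. Eigenvectors normalized by $e\cdot e=1$, without complex conjugation, are unique up to sign. They yield a holomorphic change of basis that is bounded together with its inverse and its derivatives. In this basis \eqref{lin} reads
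\[
(\partial_t+\Lambda_i\partial_x)b_i=(Bb)_i+g_i
\]
with a bounded holomorphic matrix $B$. Let $C_0$ bound $|\Lambda_i|$ and $|\partial_x\Lambda_i|$. Then $|\Im\Lambda_i|\le C_0|\Im x|$ for real $t$. With $K=C_0+1$ and $T'=T+r_0$ we define
\[
\delta=\psi(\Re t)-|\Im x|-K|\Im t|,\qquad
\psi(y)=\begin{cases}r_0(\e^{-Ky}-\e^{-KT'}),&y\ge0,\\ \psi(0)+Ky,&y\le0.\end{cases}
\]
On $[0,T]\times\R$ we have $\delta\ge\psi(T)>0$.

From $(t,x)\in\Omega$ we follow the complex characteristic $\dd x/\dd t=\Lambda_i$, moving the time first vertically to $\Re t$ and then along the real axis to $0$. On the vertical part, and for negative real times, $\delta$ increases at a rate of at least $K-C_0=1$. For positive real times we have $|\Im x|<\psi$, so the rate is at least
\[
-\psi'-C_0\psi\ge Kr_0\e^{-KT'} .
\]
Hence the characteristic stays in $\Omega$ and $\delta$ increases at a uniform positive rate. The path has bounded length, so $w$ changes by a bounded factor along it.

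Let $(Jg)_i$ be the integral of $g_i$ along this characteristic, from time $0$ to time $t$. It is unchanged under small deformations of the time path. It is therefore holomorphic in $(t,x)$ and solves $(\partial_t+\Lambda_i\partial_x)(Jg)_i=g_i$ with zero initial value. The non-increasing function $M_g(y)=\sup\{|g|/w:\delta\ge y\}$, taken to be $0$ if the set is empty, satisfies
\[
M_{Jg}(y)\le C\int_y^1M_g(y')\,\dd y' .
\]
This gives $M_{Jg}(y)\le Cn^{-1}y^{-n}|g|_{n+1}$ and, by iteration, $M_{(JB)^lJg}\le(C^l/l!)\,M_{Jg}$. So the series $b=\sum_{l\ge0}(JB)^lJg$ converges locally uniformly, solves the problem and satisfies \eqref{gain}.
\end{proof}

\begin{remark}\label{rem:ck}
Suppose that $\bar a(0,\cdot)$ maps $\R^d$ into a compact subset of $\mathcal A$, is holomorphic in a strip with gradient $O(w)$, and that $\bar k(0,\cdot)$ is a gradient. The Cauchy--Kovalevskaya theorem gives a bounded holomorphic solution of \eqref{whitham} for small $|t|$ and $|\Im x|$. Its first derivatives solve the homogeneous linearized equation. Part (a) of the proof uses only the boundedness of the $A_j$. Applied after subtracting the initial values, it shows that these derivatives remain $O(w)$ on a smaller domain. Thus $\bar a$ is an analytic modulation on some interval $[0,T]$.
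\end{remark}

\subsection{Formal solution of the modulation system}

From now on $\bar U$, $\bar\kappa$, $\bar\mu_i$ and $\bar W$ refer to the wave train with parameter $\bar a(t,x)$. All spaces are complexified and all products are extended bilinearly. We fix $s=\ell+1$. We take $\Omega$ so thin that these quantities, the inverse of $\Phi_W$ and the inverse of the matrix $(\av{\bar\mu_i\cdot\bar\mu_j})$ are bounded and holomorphic on $\Omega$. This is possible by Lemma~\ref{lem:border}, (A2) and the compactness of $\cK$.

With the unit vectors $e_j$ of $\R^d$, put $\Psi_j^\eps(W,a)=\bigl((\av{\sigma_{ij}^\eps(U,\kappa)})_{i=1}^p,\,-\omega e_j\bigr)$. The modulation system is
\begin{equation}\label{modsys}
\Phi^\eps(W,a)=0,\qquad\partial_ta+\sum_{j=1}^d\partial_j\Psi_j^\eps(W,a)=0,\qquad a(0,\cdot)=\bar a(0,\cdot).
\end{equation}
Only $a$ is given an evolution equation and initial values. The first equation determines $W$.

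\begin{lemma}\label{lem:formal}
System \eqref{modsys} has a formal power series solution
\[
W=\bar W+\sum_{n\ge1}\eps^nW_n,\qquad a=\bar a+\sum_{n\ge1}\eps^na_n,
\]
with coefficients that are holomorphic on $\Omega$ and real for real $(t,x)$, such that:
\begin{itemize}
\item[(a)] $|(W_n,a_n)|_n\le n!\,h^{-n}$ for some $h>0$, where the $U$-component is measured in $H^{s+r}(\T)$;
\item[(b)] every coefficient of $\kappa=(\omega,k)$ is a gradient, and $\cE^\eps(U,\kappa)=0$ as a formal series.
\end{itemize}
\end{lemma}

\begin{proof}
The proof has four steps. The constants in it are independent of $h\in(0,1]$.

(i) (\emph{A Banach space of formal series.}) Let $\cG$ be the space of series $v=\sum_{n\ge1}\eps^nv_n$ with
\[
\|v\|_\cG=\sum_{n\ge1}\frac{h^n}{n!}\,|v_n|_n<\infty .
\]
We use the same symbol for all target spaces. Since $w\le1$ and $n!\,n'!\le(n+n')!$, a multilinear map that depends holomorphically on $(t,x)\in\Omega$ and has norm at most $C$ acts on $\cG$ with norm at most $C$. From \eqref{nagumo} and \eqref{gain} we obtain
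\begin{equation}\label{ops}
\|\eps\partial_jv\|_\cG\le Ch\,\|v\|_\cG,\qquad\|\cS\partial_jv\|_\cG\le C\,\|v\|_\cG .
\end{equation}
If $f$ is holomorphic near $\cK$, then $\nabla\bar a=O(w)$ also gives
\begin{equation}\label{source}
\|\eps\partial_jf(\bar a)\|_\cG\le Ch .
\end{equation}

(ii) (\emph{The nonlinear terms.}) Write $W=\bar W+Z$ and $a=\bar a+b$, with $(Z,b)$ in the closed ball of radius $\sqrt h$ in $\cG$. We call a map from this ball to $\cG$ \emph{small} if its value at $0$ has norm $O(h)$ and its Lipschitz constant is $O(\sqrt h)$.

Let $|\alpha|\le r$. On multiplying out $D^\alpha$, every term of $D^\alpha U-\kappa^\alpha\partial_\theta^{|\alpha|}U$ contains at least one operator $\eps\partial_j$. By \eqref{ops} and \eqref{source}, this difference is a small map with values in $H^s(\T)$. The terms of $\kappa^\alpha\partial_\theta^{|\alpha|}U$ of degree at least two in $(Z,b)$ are small as well. Therefore
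\[
y_\alpha:=D^\alpha U-\bar\kappa^\alpha\partial_\theta^{|\alpha|}\bar U
\]
is the linearization of $\kappa^\alpha\partial_\theta^{|\alpha|}U$ in the direction $(Z,b)$ plus a small map.

Let $G$ be one of $\cE$, $\rho_i$, $\sigma_i$. Since $H^s(\T)$ is a Banach algebra, composition with $G$ is bounded and holomorphic on an $H^s$-ball of fixed radius about $(\bar\kappa^\alpha\partial_\theta^{|\alpha|}\bar U)_\alpha$, uniformly on the thin domain $\Omega$. Its Taylor term of degree $l$ is given by an $l$-linear map of norm at most $C^{l+1}$. As $\|y\|_\cG=O(\sqrt h)$, the Taylor series in $y=(y_\alpha)$ converges in $\cG$ for small $h$, and the sum of the terms of degree $l\ge2$ is small. We conclude that
\begin{align*}
\Phi^\eps(W,a)&=\Phi_WZ+\Phi_ab+R(Z,b),\\
\Psi_j^\eps(W,a)&=F_j(\bar a)+\Psi_{j,W}Z+\Psi_{j,a}b+R_j(Z,b),
\end{align*}
with small maps $R$ and $R_j$. The subscripts $W$ and $a$ denote derivatives of $\Phi^0$ and $\Psi_j^0$ at $(\bar W,\bar a)$.

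(iii) (\emph{Contraction.}) For fixed $(t,x)$, the solutions of $\Phi^0(W,a)=0$ near $(\bar W,\bar a)$ are phase shifts of the wave trains of our family. Averages do not depend on the phase, so $\Psi_j^0=F_j(a)$ on these solutions. Differentiation in $a$ gives
\[
\Psi_{j,a}-\Psi_{j,W}\Phi_W^{-1}\Phi_a=F_j'(\bar a)=A_j .
\]
Since $\bar a$ solves \eqref{whitham}, a solution of \eqref{modsys} is obtained from any fixed point of the map $(Z,b)\mapsto(Z^+,b^+)$ defined by
\begin{align*}
b^+&=-\sum_{j=1}^d\cS\partial_j\bigl(R_j(Z,b)-\Psi_{j,W}\Phi_W^{-1}R(Z,b)\bigr),\\
Z^+&=-\Phi_W^{-1}\bigl(\Phi_ab^++R(Z,b)\bigr).
\end{align*}
This map is small by \eqref{ops}. For sufficiently small $h$ it is therefore a contraction of the ball of radius $\sqrt h$ into itself. It preserves reality at real points. Its fixed point has norm at most $1$, which gives (a).

(iv) (\emph{The multipliers vanish.}) System \eqref{modsys} contains $\partial_tk=\nabla_x\omega$ with $k(0,\cdot)=\nabla_x\phi(0,\cdot)$. Hence $\kappa$ is the gradient of the series $\phi(0,x)+\int_0^t\omega\,\dd t'$, and \eqref{avcons} holds as an identity of formal series. Its right-hand side vanishes by \eqref{modsys}, because $\av{\rho^\eps}=I$. With the first component of \eqref{Phi} we find
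\[
\sum_{j=1}^p\av{\mu_i^\eps\cdot\bar\mu_j}\,\lambda_j=0,\qquad i=1,\dots,p.
\]
The matrix of this system has the invertible constant term $(\av{\bar\mu_i\cdot\bar\mu_j})$. Hence $\lambda=0$, and so $\cE^\eps(U,\kappa)=0$.
\end{proof}

\subsection{Truncation of the series}

\begin{proof}[Proof of Theorem~\ref{thm:mfe}]
Take $\Omega$, $T_0$, $\delta_0$ from Lemma~\ref{lem:lin}, which accounts for (c), and $h$ from Lemma~\ref{lem:formal}. Let $U^{[N]}(\zeta)$ and $\kappa^{[N]}(\zeta)$ be the series truncated after the $N$th power, with a complex number $\zeta$ in place of $\eps$. Put $\eps_N=h\delta_0/(2N)$.

On $\{\delta>\delta_0\}$ the $n$th coefficients are bounded by $n!\,(h\delta_0)^{-n}w$. Since $n!\le N^{n-1}$ for $1\le n\le N$, we have there
\begin{equation}\label{trunc}
\|U^{[N]}(\zeta)-\bar U\|_{H^{s+r}}+|\kappa^{[N]}(\zeta)-\bar\kappa|\le C|\zeta|\,w\qquad\text{for }|\zeta|\le\eps_N ,
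\end{equation}
with $C$ independent of $N$. In the same way, the terms with $2\le n\le N$ sum to $O(|\zeta|^2w)$. By Cauchy's estimate these bounds extend, on $\{\delta>2\delta_0\}$, to any fixed number of derivatives in $(t,x)$.

For large $N$ and $(t,x)$ in this smaller set, the defect
\[
\Delta_N(\zeta)=\cE^\zeta\bigl(U^{[N]}(\zeta),\kappa^{[N]}(\zeta)\bigr)\in H^s(\T)
\]
is thus defined and holomorphic for $|\zeta|\le\eps_N$. It is bounded by $Cw$, because the arguments of $\cE$ differ by $O(|\zeta|w)$ from those of an exact wave train. Its Taylor coefficients of orders $0,\dots,N$ are those of the formal series $\cE^\eps(U,\kappa)$, which vanish. The Schwarz lemma gives
\[
\|\Delta_N(\eps)\|_{H^s}\le Cw\,(\eps/\eps_N)^{N+1}.
\]
We choose $c=h\delta_0/(2\e)$ and $N=\lfloor c/\eps\rfloor$. Then $\eps/\eps_N\le1/\e$, and the right-hand side is at most $Cw\,\e^{-c/\eps}$. Another use of Cauchy's estimate gives the same bound for the $(t,x)$-derivatives up to order $\ell$ on $[0,T_0]\times\R^d$.

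We now set
\[
\tilde U=U^{[N]}(\eps),\qquad\tilde\phi=\phi(0,x)+\int_0^t\omega^{[N]}(\eps)\,\dd t',\qquad\phi_1=\int_0^t\omega_1\,\dd t' .
\]
Then $\nabla_{t,x}\tilde\phi=\kappa^{[N]}(\eps)$, so $\cE[\tilde u]$ is the value of $\Delta_N(\eps)$ at $\theta=\tilde\phi/\eps$. Derivatives in $(\tau,\xi)$ act as the operators $D_j$, and $H^s(\T)\subset C^\ell(\T)$. This proves (b). Part (a) follows from \eqref{trunc} and from $\tilde\phi/\eps=\phi/\eps+\phi_1+O(\eps w)$, both of which hold with derivatives.
\end{proof}

\section{Time scale $\eps^{-1}$: error bounds without stability assumptions}

We write $\|\cdot\|_j$ for the norm of $H^j(\R^d)$ in the variable $\xi$. Errors are measured by
\[
\|v\|=\bigl(\|v\|_d^2+\|\nabla_\xi v\|_d^2+\|v_\tau\|_d^2\bigr)^{1/2}\ \text{ for \eqref{kg}},\qquad
\|v\|=\|v\|_3\ \text{ for \eqref{kdv}}.
\]
Let $\tilde u$ be given by Theorem~\ref{thm:mfe} with $\ell=d+3$. Its derivatives up to order $\ell$ are bounded independently of $\eps$. The $L^2$ norm of $w(\eps\,\cdot)$ is $O(\eps^{-d/2})$. After decreasing $c$ we therefore have, for small $\eps$,
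\begin{equation}\label{defect}
\|\cE[\tilde u](\tau)\|_\ell\le\e^{-c/\eps},\qquad0\le\tau\le T_0/\eps .
\end{equation}
We keep this value of $c$ from now on.

\begin{theorem}\label{thm:short}
Let $\bar a$ be an analytic modulation of a family of non-degenerate wave trains of \eqref{kg} or \eqref{kdv}. There is $T_1>0$ such that the following holds for all sufficiently small $\eps$. For all initial data with $\|(u-\tilde u)(0)\|\le\e^{-c/\eps}$, the solution $u$ exists for $0\le\tau\le T_1/\eps$ and satisfies
\begin{equation}\label{main}
\sup_{\xi\in\R^d}\ \Bigl|u(\tau,\xi)-U\Bigl(\frac{\phi(\eps\tau,\eps\xi)}\eps+\phi_1(\eps\tau,\eps\xi);\ \bar a(\eps\tau,\eps\xi)\Bigr)\Bigr|\le C\eps .
\end{equation}
Here $T_1$ and $C$ depend on $V$, the family of waves and $\bar a$, but not on $\eps$ or $\tau$.
\end{theorem}

\begin{proof}
Let $v=u-\tilde u$ and $f(v)=V'(\tilde u+v)-V'(\tilde u)$. For \eqref{kg} we have
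\[
v_{\tau\tau}-\Delta v+v=v-f(v)-\cE[\tilde u].
\]
As $H^d(\R^d)$ is an algebra and the derivatives of $\tilde u$ are bounded, $\|f(v)\|_d\le C\|v\|_d$ for small $\|v\|_d$. For \eqref{kdv} we have
\begin{equation}\label{err}
v_\tau+v_{\xi\xi\xi}+f(v)_\xi=-\cE[\tilde u].
\end{equation}
Let $j\in\{2,3\}$ and $i\le j$. For small $\|v\|_j$, the function $\partial_\xi^{i+1}f(v)$ equals $V''(\tilde u+v)\,\partial_\xi^{i+1}v$ up to terms bounded in $L^2$ by $C\|v\|_j$. After multiplication by $\partial_\xi^iv$, the leading term is integrated by parts.

In both cases we obtain, as long as $\|v\|$ is below a fixed threshold,
\begin{equation}\label{gronwall}
\frac{\dd}{\dd\tau}\|v\|\le L\|v\|+\e^{-c/\eps},
\end{equation}
with $L>0$ independent of $\eps$. For \eqref{kdv} the same inequality holds in the norm $\|\cdot\|_2$. Local existence, uniqueness, and continuation while $\|v\|$ stays small are standard. They follow from Duhamel's formula for \eqref{kg} and from the energy method for \eqref{err}; cf.\ \cite{K83}. Here and below, energy identities are justified by the usual regularization.

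Put $T_1=\min(T_0,c/(2L))$. For $\tau\le T_1/\eps$ and small $\eps$, \eqref{gronwall} gives
\[
\|v(\tau)\|\le(1+\tau)\,\e^{L\tau}\e^{-c/\eps}\le\e^{-c/(3\eps)} .
\]
So the threshold is never reached. Sobolev's embedding and Theorem~\ref{thm:mfe}(a) yield \eqref{main}.
\end{proof}

\begin{remark}
The form of the equation enters only through local solvability and \eqref{gronwall}. The conclusion thus holds for every equation of Section 2 that has these two properties in a Sobolev norm controlling the maximum norm.
\end{remark}

\section{Time scale $\eps^{-1}$: stable wave trains on the whole interval}

We now consider \eqref{kdv}. In the frame moving with the wave train of parameter $a$, the linearized equation is $v_\tau=\cL_av$, where
\[
\cL_av=-v_{\xi\xi\xi}-(q_av)_\xi,\qquad q_a(\xi)=V''(U(k\xi;a))+\omega(a)/k .
\]
The wave train is spectrally stable if the spectrum of $\cL_a$ on $L^2(\R)$ lies in $\{\Re z\le0\}$.

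\begin{theorem}\label{thm:long}
Let $\bar a$ be an analytic modulation on $[0,T]$ of a family of non-degenerate wave trains of \eqref{kdv}, with values in the compact set $\cK$. Assume that \eqref{whitham} is strictly hyperbolic on $\cK$, and take $\tilde u$ and $c$ such that \eqref{defect} holds with $T_0=T$.
\begin{itemize}
\item[(a)] If the wave trains with $a\in\cK$ are spectrally stable, then Theorem~\ref{thm:short} holds with $T_1=T$.
\item[(b)] The same is true if their spectra lie in $\{\Re z\le\gamma\}$ for some $\gamma$ with $0\le\gamma<c/T$.
\end{itemize}
\end{theorem}

\begin{remark}
For the Korteweg--de Vries equation itself, all cnoidal waves satisfy the determinant condition of Lemma~\ref{lem:kdv} \cite{BJK11}, have strictly hyperbolic modulation equations \cite{Lev88}, and are spectrally stable \cite{BD09}. Spectral stability of small waves for some non-integrable power nonlinearities is shown in \cite{HK08}. These facts are not used in the proof.
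\end{remark}

\subsection{Growth bounds for exact wave trains}

We first show that high frequencies are not amplified. The correction term in the energy comes from Kato's smoothing identity \cite{K83}. We use the norms $\|v\|_j^2=\sum_{i\le j}\int|\partial_\xi^iv|^2$.

\begin{lemma}\label{lem:high}
Let $q(\tau,\xi)$ be real with bounded derivatives up to order $4$, and let $j\in\{1,2,3\}$. The solutions of $v_\tau+v_{\xi\xi\xi}+(qv)_\xi=0$ satisfy
\begin{equation}\label{Hj}
\Bigl|\frac{\dd}{\dd\tau}H_j(v)\Bigr|\le C\|v\|_{j-1}\|v\|_j,\qquad
H_j(v)=\|v\|_j^2-\frac{2j+1}3\int q\,|\partial_\xi^{j-1}v|^2 ,
\end{equation}
and consequently
\begin{equation}\label{high}
\|v(\tau)\|_j^2\le\|v(0)\|_j^2+C(\tau)\,\|v(0)\|_{j-1}\|v(0)\|_j .
\end{equation}
If $q$ is periodic in $\xi$, the same holds for solutions that are periodic up to a factor of modulus one, with integrals over a period. The constants depend on $q$ only through the stated bounds.
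\end{lemma}

\begin{proof}
The function $z=\partial_\xi^jv$ satisfies $z_\tau+z_{\xi\xi\xi}+qz_\xi+(j+1)q_\xi z=O(\|v\|_{j-1})$ in $L^2$. Hence
\[
\frac{\dd}{\dd\tau}\int|z|^2=-(2j+1)\int q_\xi|z|^2+O(\|v\|_{j-1}\|v\|_j).
\]
The same computation gives $\bigl|\frac{\dd}{\dd\tau}\|v\|_i^2\bigr|\le C\|v\|_i^2$ for $0\le i\le3$. The function $y=\partial_\xi^{j-1}v$ satisfies $y_\tau+y_{\xi\xi\xi}=O(\|v\|_j)$ in $L^2$, and integration by parts shows that
\[
-2\Re\int q\,\overline y\,y_{\xi\xi\xi}=-3\int q_\xi|y_\xi|^2+\int q_{\xi\xi\xi}|y|^2 .
\]
Therefore
\[
\frac{\dd}{\dd\tau}\int q|y|^2=-3\int q_\xi|z|^2+O(\|v\|_{j-1}\|v\|_j).
\]
The terms $\int q_\xi|z|^2$ cancel in the derivative of $H_j$, which proves \eqref{Hj}. Integrating it and using $\|v(\tau)\|_i\le\e^{C\tau}\|v(0)\|_i$ gives \eqref{high}.
\end{proof}

\begin{lemma}\label{lem:frozen}
Suppose that the spectrum of $\cL_a$ lies in $\{\Re z\le\gamma\}$ for all $a\in\cK$, where $\gamma\ge0$. For every $\eta>\gamma$ there is $M\ge1$ such that
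\[
\|\e^{\tau\cL_a}v\|_1\le M\e^{\eta\tau}\|v\|_1\qquad\text{for all }\tau\ge0,\ a\in\cK,\ v\in H^1(\R).
\]
\end{lemma}

\begin{proof}
By the Bloch decomposition it suffices to prove the bound, uniformly in $\beta\in[0,1]$, on the space of locally $H^1$ functions with $v(\xi+2\pi/k)=\e^{2\pi\iu\beta}v(\xi)$. Let $S_{a,\beta}(\tau)$ be the solution operator on this space. Let $P_R$ be the orthogonal projection onto the modes $\e^{\iu(n+\beta)k\xi}$ with $|n|\le R$. On the range of $1-P_R$ we have $\|v\|_0\le CR^{-1}\|v\|_1$. By \eqref{high} with $j=1$, for every $\tau$ there is thus an $R$, independent of $(a,\beta)$, with
\begin{equation}\label{ess}
\|S_{a,\beta}(\tau)(1-P_R)\|\le2 .
\end{equation}

Every power of $S_{a,\beta}(1)$ is therefore within distance $2$ of an operator of finite rank. So its essential spectral radius is at most $1$, and its spectrum outside the unit disc consists of eigenvalues of finite multiplicity. The semigroup leaves the eigenspaces invariant. Each of these eigenvalues is hence of the form $\e^z$, where $\cL_av=zv$ has a bounded solution $v\ne0$. Cutting off $v$ on long intervals shows that $z$ is in the spectrum on $L^2(\R)$. The spectral radius of $S_{a,\beta}(1)$ is thus at most $\e^\gamma$.

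For given $(a,\beta)$ we can now choose an integer $\tau_*$ with $\|S_{a,\beta}(\tau_*)\|+3\le\e^{\eta\tau_*}$. Take $R$ as in \eqref{ess} for $\tau_*$. The substitution $v(\xi)=\e^{\iu\beta k\xi}\check v(k\xi)$ leads to an equation on the fixed circle $\T$, whose coefficients and norm depend smoothly on $(a,\beta)$. Solutions with smooth data depend continuously on these parameters, by Duhamel's formula. As $P_R$ has finite rank, $\|S_{a,\beta}(\tau_*)P_R\|$ is continuous in $(a,\beta)$. With \eqref{ess} we obtain
\[
\|S_{a',\beta'}(\tau_*)\|\le\|S_{a,\beta}(\tau_*)\|+1+2\le\e^{\eta\tau_*}
\]
for all $(a',\beta')$ near $(a,\beta)$. The semigroup property and the bound $\e^{C\tau}$ for $\tau\le\tau_*$ give the assertion in this neighbourhood. Finitely many such neighbourhoods cover $\cK\times[0,1]$.
\end{proof}

\subsection{From exact to modulated wave trains}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
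It suffices to prove (b). Choose $\gamma<\eta<\eta'<c/T$, take $M$ from Lemma~\ref{lem:frozen}, and fix $\tau_0$ with
\begin{equation}\label{tau0}
3M\e^{\eta\tau_0}\le\e^{\eta'\tau_0}.
\end{equation}
The constants $C$ below may depend on $\tau_0$, but not on $\eps$. We abbreviate $r_\eps=\e^{-c/\eps}$ and write \eqref{err} as
\[
v_\tau+v_{\xi\xi\xi}+(qv)_\xi=-g(v)_\xi-\cE[\tilde u],\qquad q=V''(\tilde u),\quad g(v)=f(v)-qv=O(v^2).
\]
Consider an interval $[\tau_1,\tau_1+\tau_0]\subset[0,T/\eps]$. Let $v^-$ and $v^+$ be the values of $v$ at its left and right ends, and assume $\|v^-\|_3\le\eps$. By \eqref{gronwall}, the solution exists on this interval and
\begin{equation}\label{crude}
\|v(\tau)\|_j\le C(\|v^-\|_j+r_\eps),\qquad j=2,3 .
\end{equation}
We estimate $v^+$ in two norms and then patch the intervals together.

(i) (\emph{The norm $\|\cdot\|_3$.}) We repeat the computation of \eqref{Hj} for $j=3$. The defect adds $O(r_\eps\|v\|_3)$ to the derivative of $H_3$. The term $g(v)_\xi$ adds $O(\|v\|_3^3)$. Indeed, its only contribution with four derivatives of $v$ is a multiple of $\int(V''(\tilde u+v)-q)\,\partial_\xi^3v\,\partial_\xi^4v$, which we integrate by parts. With \eqref{crude} we find
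\[
\|v^+\|_3^2\le\|v^-\|_3^2+C\bigl(\|v^-\|_2+\eps\|v^-\|_3+r_\eps\bigr)\bigl(\|v^-\|_3+r_\eps\bigr).
\]
The interpolation inequality $\|v\|_2^2\le C\|v\|_1\|v\|_3$ and Young's inequality give, for small $\eps$,
\begin{equation}\label{step3}
\|v^+\|_3\le2\|v^-\|_3+C\|v^-\|_1+Cr_\eps .
\end{equation}

(ii) (\emph{The norm $\|\cdot\|_1$.}) Take a real $\chi\in C_c^\infty(\R)$ with $\sum_{n\in\mathbb Z}\chi(\cdot-n)^2=1$, and put $\chi_n(\xi)=\chi(\eps^{1/3}\xi-n)$. Since $\sum_n\chi_n\chi_n'=0$, we have for small $\eps$
\begin{equation}\label{ims}
\|v\|_1^2\le\sum_n\|\chi_nv\|_1^2\le4\|v\|_1^2 .
\end{equation}
Let $a^{(n)}=\bar a(\eps\tau_1,\eps^{2/3}n)\in\cK$. On $[\tau_1,\tau_1+\tau_0]\times\operatorname{supp}\chi_n$ the slow variables change by $O(\eps^{2/3})$. The $(\tau,\xi)$-gradient of the phase $\phi/\eps+\phi_1$ therefore differs by $O(\eps^{2/3})$ from the frequency and wave number of the wave train with parameter $a^{(n)}$. The set has diameter $O(\eps^{-1/3})$. By Theorem~\ref{thm:mfe}(a), $\tilde u$ and its first two $\xi$-derivatives are thus $O(\eps^{1/3})$-close on this set to those of a translate $u^{(n)}$ of that wave train. These bounds are uniform in $n$ and $\tau_1$.

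The function $v_n=\chi_nv$ solves
\[
\partial_\tau v_n+\partial_\xi^3v_n+\bigl(V''(u^{(n)})v_n\bigr)_\xi=g_n,
\]
where
\[
g_n=[\partial_\xi^3,\chi_n]v+\chi_n'qv+\bigl((V''(u^{(n)})-q)v_n\bigr)_\xi-\chi_n\bigl(g(v)_\xi+\cE[\tilde u]\bigr).
\]
The derivatives of $\chi_n$ are $O(\eps^{1/3})$, the supports have bounded overlap, and $\|g(v)\|_2\le C\eps\|v\|_3$. Hence
\[
\Bigl(\sum_n\|g_n\|_1^2\Bigr)^{1/2}\le C\bigl(\eps^{1/3}\|v\|_3+r_\eps\bigr).
\]
Up to translations, the solution operator of the equation for $v_n$ is that of Lemma~\ref{lem:frozen}. Duhamel's formula, Minkowski's inequality, \eqref{crude} and \eqref{ims} give
\begin{equation}\label{step1}
\|v^+\|_1\le2M\e^{\eta\tau_0}\|v^-\|_1+C\eps^{1/3}\|v^-\|_3+Cr_\eps .
\end{equation}

(iii) (\emph{Patching.}) Let $\mathcal N(v)=\|v\|_1+\eps^{1/6}\|v\|_3$. For small $\eps$, \eqref{step3}, \eqref{step1} and \eqref{tau0} yield
\begin{align*}
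\mathcal N(v^+)&\le\bigl(2M\e^{\eta\tau_0}+C\eps^{1/6}\bigr)\|v^-\|_1+\bigl(2+C\eps^{1/6}\bigr)\eps^{1/6}\|v^-\|_3+Cr_\eps\\
&\le\e^{\eta'\tau_0}\,\mathcal N(v^-)+Cr_\eps .
\end{align*}
We start from $\mathcal N(v(0))\le2r_\eps$ and sum the geometric series. As long as $n\tau_0\le T/\eps$ and the assumption $\|v^-\|_3\le\eps$ has held on the preceding intervals, we obtain
\[
\|v(n\tau_0)\|_3\le C\eps^{-1/6}\,\e^{\eta'n\tau_0}\,r_\eps\le C\eps^{-1/6}\,\e^{-(c-\eta'T)/\eps},
\]
with $C$ independent of $n$. Since $\eta'T<c$, the right-hand side is less than $\eps$ for small $\eps$. By induction, the assumption holds on all intervals. Intermediate times and the last incomplete interval are covered by \eqref{gronwall}. So $v$ exists and is exponentially small in $H^3$ on $[0,T/\eps]$, and \eqref{main} follows from Theorem~\ref{thm:mfe}(a).
\end{proof}

\end{document}
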